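\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}

\begin{document}

\title[Logarithmic coarsening for the Allen-Cahn equation]
{Logarithmic Coarsening for the one dimensional Allen-Cahn Equation with Random Layers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Allen-Cahn equation on the line, started from transition layers placed at the points of a Poisson process of arbitrary intensity. We prove the logarithmic coarsening law: the typical distance between layers at time $t$ is $(\log t)^{1+o(1)}$, and the mean energy density lies between $(\log t)^{-1-o(1)}$ and $C/\log t$. The main point is the upper bound on the distance, which is false for general deterministic data. We derive the equations of motion of a layer for two ordered solutions at once, and deduce that, after an arbitrarily small polynomial perturbation of the data, a surviving domain keeps a boundary layer that hardly advances. Positive association and the symmetry between the phases then produce long domains at almost the optimal density.
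\end{abstract}

\maketitle

\section{Introduction}

\subsection{The equation}
We study the long time behaviour of
\begin{equation}\label{AC}
u_t=u_{xx}+2u(1-u^2),\qquad x\in\mathbb R,\quad t>0 .
\end{equation}
This is a rescaling of $u_t=\eps^2u_{xx}+u-u^3$. Its potential is $W(u)=\frac12(1-u^2)^2$, and its standing layers are $\pm\tanh(x-p)$.

The initial layers are random. A Poisson process of intensity $\lambda>0$ cuts the line into intervals. Let $\Sigma$ be the union of every second closed interval, the two possible choices being equally likely. Let $z_\Sigma$ be the signed distance to $\partial\Sigma$, positive in $\Sigma$. We set
\begin{equation}\label{data}
u(0,x)=\tanh z_\Sigma(x).
\end{equation}
For small $\lambda$ this is a well developed layered state. For large $\lambda$ it is a small, rapidly oscillating perturbation of the unstable state $0$.

The motion of finitely many layers is well understood. Carr and Pego \cite{CP} and Fusco and Hale \cite{FH} showed that layers at distance $\ell$ attract each other with speed of order $e^{-2\ell}$. Energy methods were developed in \cite{BK,OR,BOS}, and Chen \cite{Ch} described generation and annihilation. The approach of \cite{CP} was carried over to the Cahn-Hilliard equation by Bates and Xun \cite{BX}, and to the mixed Cahn-Hilliard / Allen-Cahn equation by Antonopoulou, Karali and Tzirakis \cite{AKT}.

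For infinitely many random layers, Nagai and Kawasaki \cite{NK} predicted that the typical domain length grows like $\log t$; see also \cite{RB,BDG}. The prediction replaces the equation by a model in which the shortest domain is repeatedly merged with its two neighbours. The mean field equation of this model was analyzed in \cite{CP2,GM}. For the equation itself, Eckmann and Rougemont \cite{ER} followed infinitely many well separated layers through collapses, and Hairer, L\^e and Rosati \cite{HLR} described the formation of interfaces from random data. Recent computations of coarsening rates in the conserved case are in \cite{HLL}. To our knowledge the logarithmic law has not been proved for \eqref{AC}.

The difficulty is to show that coarsening is not faster. Slow motion says that a domain of length $\ell$ lives for a time of order $e^{2\ell}$. It does not say that domains of length $\log t$ are frequent. One long domain might absorb a great many short ones, and periodic data with much shorter positive than negative domains converge to $-1$ exponentially fast. Applied to the exceptionally long intervals of $\Sigma$, slow motion bounds the domain length only by a power of $t$. The method of Kohn and Otto \cite{KO} needs a conservation law and also gives powers.

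\subsection{Main results}
Let $\ell(t)$ be the length of the nodal interval of $u(t,\cdot)$ containing the origin, and let
$$\cE(t)=\EE\big[\tfrac12u_x^2+W(u)\big](t,0)$$
be the mean energy density. Main Theorem \ref{main} states that, for every $\lambda>0$ and $\eps>0$,
$$(\log t)^{-1-\eps}\le \cE(t)\le \frac{C}{\log t}\qquad\text{for large }t,$$
and that $\ell(t)=(\log t)^{1+o(1)}$ in probability. This establishes the logarithmic law with its exact exponent. We do not remove the factor $(\log t)^\eps$, and we do not identify the limiting distribution of the lengths.

Section \ref{det} is deterministic. From \cite{CP,BX,AKT} we take the following scheme: glue standing layers into an approximate solution, require the residual to be orthogonal to the tangent vector, differentiate this condition to get the equations of motion, and confine the orbit to a slow channel. Here the scheme is applied to one layer at a time, while the others may collide, and to two ordered solutions simultaneously. The result is Main Theorem \ref{channel}.

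Section \ref{rand} is probabilistic. Let $t_L$ be the median lifetime of the positive phase in a box of length $L$ surrounded by the negative phase. By symmetry, $t_L$ is also the median time that two positive walls need to fill such a box. We turn surviving domains into barriers that imitate these walls up to time $t_L$. Two barriers then fill the space between them. This yields a domain of length $L/2$, whatever the value of $t_L$ may be.

The variable $z$ and the gradient bound below go back to Modica \cite{Mo} and Ilmanen \cite{Il}, and the localized energy identity is used as in \cite{BOS}. Sprinkling and gluing by positive association are borrowed from percolation theory. Three auxiliary estimates are proved in the Appendix.

Throughout, $L$ is a large integer, $\delta=L^{-4}$, and $C,c$ are positive constants depending at most on $\lambda$.

\section{Deterministic layer dynamics}\label{det}

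\subsection{The coordinate system}
We write $u=\tanh z$ and $y=e^{-2z}$, so that $y$ is small in the positive phase. Then \eqref{AC} becomes
\begin{equation}\label{zy}
z_t=z_{xx}+2u(1-z_x^2),\qquad y_t=y_{xx}-4y+\frac{2Q(y)}{1+y},
\end{equation}
where $Q(y)=4y^2-y_x^2=4y^2(1-z_x^2)$. The derivative $z_x$ solves a parabolic equation of which $\pm1$ are solutions, so the bound $|z_x|\le1$ is preserved. \emph{All solutions below satisfy this bound.} By interior estimates, $|z_{xx}|\le C$ from one time unit after the initial time onwards.

The solution \emph{with datum} $\Sigma$, for a set $\Sigma$, is the one with $z(0)=z_\Sigma$. It is increasing in $\Sigma$. If $\Sigma^\theta$ denotes the $\theta$-neighbourhood of $\Sigma$, then $z_{\Sigma^\theta}\ge z_\Sigma+\theta$. For $\theta\ge0$ the function $z+\theta$ is a subsolution, and therefore
\begin{equation}\label{spr}
z'\ge z+\theta\ \text{ initially}\quad\Longrightarrow\quad z'\ge z+\theta\ \text{ at all later times}.
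\end{equation}
Primes always label a second solution and never denote derivatives.

For positive times the zeros of $u\not\equiv0$ are isolated \cite{An}. By the maximum principle, nodal intervals are never created and never split. They merge or disappear, so we may speak of their \emph{descendants}.

\subsection{Free energy and pressure}
Put
$$e=\tfrac12u_x^2+W(u),\qquad P=W(u)-\tfrac12u_x^2=\tfrac12(1-u^2)^2(1-z_x^2)\ge0,$$
and $\Pi(t)=\int P\,dx$. Then
\begin{equation}\label{en}
P_x=-u_xu_t,\qquad e_t=-P_{xx}-u_t^2 .
\end{equation}
A solution is \emph{confined} if initially $|z|\ge|x|-10L$. This property persists, by comparison with standing layers. Multiplying \eqref{en} by $x^2/2$ and integrating, we find for confined solutions
\begin{equation}\label{vir}
\int\Pi(t)\,dt\le CL^3 .
\end{equation}
The next lemma, proved in the Appendix, shows that the pressure measures the distance from a layered state.

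\begin{lemma}\label{prof}
Let $t\ge1$.
\begin{enumerate}
\item[(i)] If $|z_x(x)|\le\frac12$, then $\int_{x-1}^{x+1}P\ge ce^{-4|z(x)|}$. In particular $\Pi\ge ce^{-2|A|}$ for each bounded nodal interval $A$.
\item[(ii)] If $(a,b)$ is a positive nodal interval of a confined solution, then
$$y\le e^{-2(x-a)}+e^{2(x-b)}+C\Pi^{1/2}\quad\text{on }\mathbb R,$$
and $y\le e^{-2(x-a)}+C\Pi e^{2(x-a)}$ for $x\ge a$. Terms belonging to an infinite endpoint are omitted.
\end{enumerate}
\end{lemma}

The same holds for negative intervals, with $1/y$ in place of $y$. By (i) and \eqref{vir}, a solution with datum in $[-1,L+1]$ is negative everywhere before time $\frac12e^{3L}$.

\subsection{The approximate solution}
In the variable $y$, layers can be glued by addition.

\begin{lemma}\label{sup}
Let $y,y_1,\dots,y_n$ be solutions on $[t_1,t_2]$ and $Y=\sum_jy_j$. Let $\beta\ge0$ be integrable, and let $\zeta_0\ge0$ and $\alpha_0\in[\frac12,1]$ satisfy
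$$8\zeta_0+256\int_{t_1}^{t_2}\beta\le\log(1/\alpha_0).$$
Define $\zeta,\alpha$ by $\dot\zeta=-2\zeta+32\beta$, $\dot\alpha=16\zeta\alpha$, $\zeta(t_1)=\zeta_0$, $\alpha(t_1)=\alpha_0$. Suppose that $y\le\alpha Y+\zeta$ at time $t_1$, and that
$$\sum_{i<j}\frac{y_iy_j}{1+Y}\le\beta(t)\qquad\text{wherever }y>\alpha Y+\zeta .$$
Then $y\le\alpha Y+\zeta$ on $[t_1,t_2]$, and $\alpha\le\alpha_0\exp(8\zeta_0+256\int\beta)\le1$.
\end{lemma}

\begin{proof}
We have $\int\zeta\le\zeta_0/2+16\int\beta$ and $\zeta\le\zeta_0+32\int\beta\le\frac14$. This gives the bound on $\alpha$. Put $\bar y=\alpha Y+\zeta$. Since $|\partial_xy_j|\le2y_j$,
$$Q(\bar y)\le\alpha^2\Big(\sum_jQ(y_j)+16\sum_{i<j}y_iy_j\Big)+8\alpha\zeta Y+4\zeta^2 .$$
Moreover $\alpha(1+Y)\le1+\bar y$ and $Q(y_j)\ge0$. Hence, wherever $y>\bar y$,
$$\bar y_t-\bar y_{xx}+4\bar y-\frac{2Q(\bar y)}{1+\bar y}\ge(\dot\alpha-16\alpha\zeta)Y+\dot\zeta+4\zeta-8\zeta^2-32\beta\ge0 .$$
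Thus $(1-\bar y)/(1+\bar y)$ is a bounded subsolution of \eqref{AC} wherever it exceeds $u$. The maximum principle concludes the proof.
\end{proof}

\begin{corollary}\label{slow}
Suppose $y(t_1)\le e^{-2(x-a)}+e^{2(x-b)}+\zeta_0$, and put $\eta=C\big(\zeta_0+(1+t-t_1)e^{-2(b-a)}\big)$. If $\eta\le\frac14$, then
$$y(t)\le(1+\eta)\big(e^{-2(x-a)}+e^{2(x-b)}\big)+\eta .$$
In particular $u(t)>0$ on $[a+1,b-1]$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{sup} to the two exponentials multiplied by $1+\eta$, with $\alpha_0=(1+\eta)^{-1}$ and $\beta=4e^{-2(b-a)}$.
\end{proof}

\subsection{Walls and barriers}
Let $|q|\le2L$ and $[t_1,t_2]\subset[0,e^{3L}]$. A \emph{wall at $q$} is a confined solution $\tilde u$ on $[t_1,t_2]$ with $\tilde z(t_1,x)\ge q-x$. Then $\tilde y\le e^{2(x-q)}$ at all times. Let $X(t)\ge q$ be the minimum of $5L$ and the first zero of $\tilde u(t)$. The \emph{lag} of the wall is
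$$\Lambda=\int_{t_1}^{t_2}e^{-2(X(t)-q)}\,dt .$$
A solution has a \emph{barrier at $p$} on $[t_1,t_2]$ if there is a measurable function $r(t)\ge1$ with
$$z(t,p+r(t))\ge r(t),\qquad\int_{t_1}^{t_2}e^{-4r(t)}\,dt\le\delta^{3/2}.$$
In that case $z(t,x)\ge x-p$ for $x\le p+r(t)$. Every larger solution has the same barrier.

\begin{lemma}\label{wall}
Let $\tilde u$ be a wall at $q$ with $\Lambda\le L^k$, where $k\ge3$. Let $p=q-w$ with $w\ge(k+10)\log L$. Every solution satisfying
$$y(t_1)\le e^{-\delta}\big(e^{-2(x-p)}+\tilde y(t_1)\big)+\delta^2$$
has a barrier at $p+1$ on $[t_1,t_2]$.
\end{lemma}

\begin{proof}
Let $\sigma=2Q(\tilde y)/(1+\tilde y)$. Then $\sigma\le8\tilde y^2$ everywhere, $\sigma\le16\tilde P$ for $x<X$, and $\sigma\le8\tilde y\le8e^{2(x-X)}$ for $x\ge X$. For $a\le q$ put $\psi_a=\min\{1,e^{-2(x-a)}\}$. As measures, $-\partial_x^2\psi_a+4\psi_a\ge4\cdot1_{\{x<a\}}$. We test \eqref{zy} with $\psi_a$, cut off smoothly on $[5L,5L+1]$, and obtain
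$$J(a):=\iint_{x<a}\tilde y\,dx\,dt\le CL(1+\Lambda)e^{-2(q-a)}+\iint_{x<X}\sigma\psi_a\,dx\,dt .$$
By \eqref{vir}, $J(q)\le CL^{k+1}$. For $a=p$ we split the last integral at $q-w/2$. To the left of this point $\sigma\le8e^{-w}\tilde y$, and to the right $\psi_p\le e^{-w}$. Therefore $J(p)\le Ce^{-w}L^{k+1}\le CL^{-9}$.

Put $\beta(t)=\sup_{x\le p}\tilde y$. Since $\log\tilde y$ is $2$-Lipschitz, $\int\beta\le CJ(p)\le\delta^2$, and $\tilde y\le\beta e^{2(x-p)}$ for $x\ge p$. So Lemma \ref{sup} applies to $y_1=e^{-2(x-p)}$ and $y_2=\tilde y$. It gives
$$y\le e^{-2(x-p)}+\beta e^{2(x-p)}+\zeta\qquad(x\ge p),$$
where $\sup\zeta+\int\zeta\le C\delta^2$. Define $r$ by $e^{-4r}=100(\beta+\zeta^2)$. Then $r\ge1$, $y(t,p+1+r)\le e^{-2r}$, and $\int e^{-4r}\le C\delta^2$.
\end{proof}

\subsection{Equations of motion}
Let $\gamma(t)$ be a continuous curve of zeros of $u$. We define the profile, the tangent vector, the residual and its size by
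$$U=\tanh(x-\gamma),\qquad\tau=U_x,\qquad v=u-U,\qquad\nu=\int|v|\tau\,dx .$$
Since $|z_x|\le1$, we have $|u|\le|U|$. Consequently $N(u,U)=6Uv^2+2v^3$ has the sign of $U$, and $2|U|v^2\le|N|\le6v^2$. The forces exerted on the layer from the right and from the left are
$$F_\pm=\int_{\pm(x-\gamma)>0}|N|\,\tau\,dx\le12\nu .$$
Since $v$ is Lipschitz, we also have
\begin{equation}\label{ptw}
v(x)^2\le C\nu e^{2|x-\gamma|}.
\end{equation}

\begin{lemma}\label{ode}
As long as $\nu$ is sufficiently small, there is a $C^1$ function $h(t)$ with
$$|h-\gamma|\le C\nu,\qquad\tfrac43\dot h=F_+-F_-+\mathcal O(\nu^2).$$
\end{lemma}

\begin{proof}
Let $U_h=\tanh(x-h)$ and $\tau_h=\partial_xU_h$. We impose the orthogonality condition $\int(u-U_h)\tau_h=0$, that is, $\int u\tau_h=0$. The $h$-derivative of the last integral is $\int u_x\tau_h=\frac43+\mathcal O(\nu+|h-\gamma|)$. The implicit function theorem gives $h$, with $|h-\gamma|\le C\nu$.

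We differentiate the condition in time. As $\tau_h$ lies in the kernel of the operator linearized at $U_h$,
$$\dot h\int u_x\tau_h=-\int u_t\tau_h=\int N(u,U_h)\tau_h .$$
Replacing $h$ by $\gamma$ in the last integral changes it by $\mathcal O(\nu^2)$.
\end{proof}

\begin{lemma}\label{forces}
Let $u\le u'$ have zeros $\gamma$ and $\gamma'=\gamma-m$, where $0\le m\le15\log L$. If $\nu,\nu'\le L^{-100}$, then
$$F_-\le e^{-2m}F'_-+CL^{-20}(\nu+\nu'),\qquad F'_+\le e^{-2m}F_++CL^{-20}(\nu+\nu').$$
\end{lemma}

\begin{proof}
The two inequalities are exchanged by $u(x)\mapsto-u(-x)$, so we prove the first. On $[\gamma'-10\log L,\gamma]$ we have $|v|\le CL^{-25}$ by \eqref{ptw}. This interval contributes at most $CL^{-25}\nu$ to $F_-$.

Further left, $0\le U'-U\le2L^{-20}$ and $\tau\le e^{-2m}(1+CL^{-20})\tau'$. The function $|N(\cdot,U')|$ is increasing on $[U',|U'|]$, an interval that contains $u'$. Hence
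$$|N(u,U)|\le|N(\max\{u,U'\},U')|+C|v|(U'-U)\le|N(u',U')|+CL^{-20}|v| .$$
We multiply by $\tau$ and integrate.
\end{proof}

\subsection{The slow channel}
The left boundary of a surviving domain can advance a long way if neighbouring domains collapse almost simultaneously. The next Main Theorem shows that a very small perturbation of the datum avoids this.

\begin{theorem}\label{channel}
There is an absolute constant $K$ with the following property. Let $\Sigma\subset[0,L]$, and suppose that the solution with datum $\Sigma$ is positive somewhere at a time $t_f\ge L^K$. Then, for some $\theta\in[0,L^{-2}]$ and $t_0\in[1,L^K]$, the solution with $z(0)=z_\Sigma+\theta$ has a positive nodal interval $A(t_0)$ whose descendants $A(t)$ exist up to time $t_f$ and satisfy
$$\inf A(t)\ge\inf A(t_0)-K\log L .$$
\end{theorem}

\begin{proof}
\emph{Choice of two solutions.}
Consider the solutions with $z(0)=z_\Sigma+i\delta$, $0\le i\le2L$. By \eqref{vir} there is $t_0\in[1,L^K]$ at which all of them have $\Pi\le L^{5-K}$. For each of them, let $A(t)$ be the leftmost positive interval having a descendant at time $t_f$, and let $\gamma(t)=\inf A(t)$. These intervals descend from each other and never absorb a positive interval on their left. Since zeros are isolated, $\gamma$ is continuous and is the right endpoint of a negative interval $B(t)$.

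By \eqref{spr}, $\gamma$ decreases by at least $\delta$ when $i$ increases by one. All zeros lie in $[-1,L+1]$. So there are consecutive solutions $u<u'$ for which $m=\gamma-\gamma'$ satisfies
$$m(t_0)\le1,\qquad m(t)\ge\delta\quad\text{on }[t_0,t_f].$$
Let $l(t)$ be the least of the lengths of $A,B,A',B'$. By Lemma \ref{prof}, $l(t_0)\ge\frac12(K-5)\log L-C$. Let $[t_0,t_1)$ be the maximal subinterval of $[t_0,t_f)$ on which
$$m<15\log L\qquad\text{and}\qquad l>200\log L .$$

\emph{Size of the residuals.}
Call a time \emph{regular} if $\Pi,\Pi'\le L^{-202}$. For large $K$ the time $t_0$ is regular, and the irregular times have measure at most $CL^{205}$. Each $t\in(t_0,t_1]$ is therefore preceded, within $L^{206}$, by a regular time $s\in[t_0,t_1)$.

We apply Lemma \ref{prof}(ii) and Corollary \ref{slow} to $A(s)$ and to $B(s)$, with $\eta\le CL^{-101}$. This gives
$$\big|u(t,x)-\tanh(x-\gamma(s))\big|\le CL^{-101}+C\min\{1,L^{-400}e^{2|x-\gamma(s)|}\},$$
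and in particular $|\gamma(t)-\gamma(s)|\le CL^{-101}$. The same holds for $u'$. Hence $\nu,\nu'\le L^{-100}$ on $[t_0,t_1]$.

Lemma \ref{prof}(ii) also gives $|v|\le C\min\{1,\Pi e^{2|x-\gamma|}\}$. As $\Pi\ge e^{-CL}$ by Lemma \ref{prof}(i), it follows that $\nu\le CL\Pi$. Thus $\int(\nu+\nu')\,dt\le CL^4$.

\emph{Estimate of the forces.}
By Lemmas \ref{ode} and \ref{forces}, on $[t_0,t_1]$
$$\tfrac43(\dot h-\dot h')\ge(1-e^{-2m})(F_++F'_-)-\omega,\qquad\omega\ge0,\quad\int\omega\le CL^{-16}.$$
The function $\mu=h-h'+\frac34\int_{t_0}^t\omega$ differs from $m$ by less than $\delta/2$. Therefore $\dot\mu\ge c\min\{\mu,1\}(F_++F'_-)$ and $\delta/2\le\mu\le16\log L$. Integrating, and using Lemma \ref{forces} for the other two forces, we get
\begin{equation}\label{G}
\int_{t_0}^{t_1}(F_++F_-+F'_++F'_-)\,dt\le C\log L,
\end{equation}
with $C$ independent of $K$. By Lemma \ref{ode}, $|\gamma(t)-\gamma(t_0)|\le C\log L$ on $[t_0,t_1]$. If $t_1=t_f$, we are done.

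\emph{The lengths stay large.}
Suppose that $t_1<t_f$ because of the condition on $l$. For an integer $n$ with $200\log L<n<l(t_0)-4$, let $s_n\le t_1$ be the infimum of the times at which $l\le n$. By Corollary \ref{slow}, a nodal interval longer than $n+3$ at a regular time remains longer than $n+1$ during the next $2ce^{2n}$ time units. Hence $s_n-ce^{2n}>t_0$, and $n<l\le n+3$ at all regular times in $(s_n-ce^{2n},s_n)$. These times have measure at least $\frac c2e^{2n}$.

At the far end of the shortest interval the residual is of order one, so the integrand in \eqref{G} is at least $ce^{-2l}$. Every fourth $n$ thus contributes a fixed amount to \eqref{G}, on disjoint sets of times. This contradicts \eqref{G} if $K$ is large.

\emph{The layers lock each other.}
There remains the case $t_1<t_f$, $m(t_1)=15\log L$. Put $a=\gamma(t_1)-3$ and $a'=\gamma'(t_1)+3$. We claim that $u(t,a)<0<u'(t,a')$ on $[t_1,t_f]$. Then $\gamma(t)>a$ by continuity, which finishes the proof.

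Suppose that the claim first fails at time $t_2$. On $[t_1,t_2]$ we have $\gamma\ge a$ and $\gamma'\le a'$. Let $q=\gamma(t_1)+2$, and let $\tilde u$ be the wall at $q$ with $\tilde z(t_1)=\max\{z(t_1),q-x\}$. Since $\tilde u>u$ for $t>t_1$, the wall is positive on the curve $\gamma$, to the left of it, and on $A(t)$. So $X(t)\ge\min\{a+|A(t)|,5L\}$. By Lemma \ref{prof}(i) and \eqref{vir}, the lag on $[t_1,t_2]$ is at most $L^4$.

At time $t_1$ we have $z'\ge\tilde z+\delta$ for $x\ge q$. By \eqref{ptw} and the Lipschitz bound, $z'\ge x-\gamma'(t_1)-\frac12$ for $x\le q$. Lemma \ref{wall} applies with $k=4$ and $p=\gamma'(t_1)+1$, and gives $z'(t_2,a')\ge1$. The same argument for $-u'(t,-x)<-u(t,-x)$, with $B'$ in the role of $A$, gives $z(t_2,a)\le-1$. This contradicts the choice of $t_2$.
\end{proof}

\section{Random layer dynamics}\label{rand}

From now on $\Sigma$ is the random set in \eqref{data}, and $I_n=[-nL,nL]$. The indicator of $\Sigma$ is a stationary two-state Markov process. Its law is invariant under reflection and under exchange of the phases. Its finite dimensional marginals are ferromagnetic Ising chains, so increasing events are positively correlated \cite{FKG}.

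We call the components of $\mathbb R\setminus\Sigma$ \emph{gaps}. For an interval $J$, let $D_{J,\theta}\Sigma$ be obtained by shortening, by $\theta$ at both ends, every gap whose left endpoint is in $J$. Such a gap is removed if its length is at most $2\theta$. By Lemma \ref{dil} of the Appendix,
\begin{equation}\label{dens}
\PP(D_{J,\theta}\Sigma\in\cdot\,)\le2e^{2\lambda^2\theta|J|}\,\PP(\Sigma\in\cdot\,).
\end{equation}
Take $J=I_{10}$. For $\theta\le L^{-2}$ and an increasing event $\mathcal A$ determined by $\Sigma\cap I_9$, we get
\begin{equation}\label{sprinkle}
\PP(\Sigma\in\mathcal A)\ge\tfrac13\PP(\Sigma^\theta\in\mathcal A)-e^{-cL}.
\end{equation}

Fix $\rho=C\log L$ so that the following event $\mathcal R$ has probability tending to one: each interval of length $\rho$ in $I_3$ contains an integer of $\Sigma$ and a point outside $\Sigma$.

\subsection{Walls with small lag}
Let $T_+$ be the time at which the solution with datum $\Sigma\cap[0,L]$ ceases to take positive values. Let $T_-$ be the time at which the solution $\bar u$ with datum $\Sigma\cup(\mathbb R\setminus[0,L])$ ceases to take negative values. These times have the same law. Let $t_L$ be a median, so that
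\begin{equation}\label{med}
\PP(T_+\ge t_L)\ge\tfrac12,\qquad\PP(T_-\le t_L)\ge\tfrac12 .
\end{equation}
We set $t^*=t_L+L^4\le e^{3L}$.

An integer $q\in\Sigma\cap[-L,3L/2]$ is a \emph{start} if the wall with datum $(-\infty,q]\cup(\Sigma\cap[q,2L])$ has lag at most $L^k$ on $[0,t^*]$. This is an increasing condition on $\Sigma\cap[q,2L]$.

\begin{proposition}\label{start}
There is $k=k(\lambda)\ge3$ such that, for large $L$, a start exists with probability at least $1/7$.
\end{proposition}

\begin{proof}
The lag never exceeds $t^*$, so we may assume $t_L\ge L^K+1$. On $\mathcal R\cap\{T_+\ge t_L\}$ we apply Theorem \ref{channel} to $\Sigma\cap[0,L]$, with $t_f=t_L-1$. Let $x_0=\inf A(t_0)$, and choose an integer $q\in\Sigma\cap(x_0,x_0+\rho+1]$.

The wall at $q$ built from $\Sigma^{L^{-2}}$ lies above the solution given by the theorem. At time $t_0$ its first positive interval contains $A(t_0)$, so it contains $A(t)$ up to time $t_f$. Hence $X(t)\ge x_0-K\log L+|A(t)|$ on $[t_0,t_f]$. By Lemma \ref{prof}(i) and \eqref{vir},
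$$\Lambda\le L^K+L^4+1+Ce^{2\rho}L^{2K+3}\le L^k$$
for a suitable $k$. Thus $\Sigma^{L^{-2}}$ has a start with probability at least $\frac12-o(1)$, and \eqref{sprinkle} applies.
\end{proof}

\subsection{From walls to barriers}
A start becomes a barrier when a positive region of length $C\log L$ lies on its left. The cost of such a region is described by the following property.

\medskip
\noindent$(H_\kappa)$\ \emph{For each $\zeta_0>0$ there are $T_0\ge0$ and $b,c_0>0$ such that, for all $w\ge1$, the solution with datum $\Sigma\cap[-w-b,b]$ satisfies $y(T_0,\cdot)\le\zeta_0$ on $[-w,0]$ with probability at least $c_0e^{-\kappa w}$.}
\medskip

Property $(H_\lambda)$ holds with $T_0=0$, since $[-w-b,b]\subset\Sigma$ has probability $\frac12e^{-\lambda(w+2b)}$. We shall see later that $(H_\kappa)$ holds for all $\kappa>0$. Put $T=5\log L$.

\begin{proposition}\label{barrier}
Assume $(H_\kappa)$ and let $0<\eps<\frac14$. For large $L$, with probability at least $L^{-C(\kappa+\eps)}$, the solution with datum $\Sigma\cap I_4$ has a barrier on $[T,t^*]$ at some point of $I_2$.
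\end{proposition}

\begin{proof}
Let $w=\lceil(k+10)\log L\rceil$, $R=100\log L+6\rho$ and $\zeta_0=\eps/20$. Take $T_0,b,c_0$ from $(H_\kappa)$. Fix a constant $d\ge2b$, large in terms of $\eps$ and $T_0$.

\emph{Modification of the datum.}
Let $E_q$ be the event that $q$ is the largest start and that the condition defining $\mathcal R$ holds in $[q,q+2R]$. It depends only on $\Sigma\cap[q,\infty)$, and $\sum_q\PP(E_q)\ge\frac18$. Let $E'_q$ be the image of $E_q$ under $D_{[q,q+R],\eps}$. By \eqref{dens}, $\PP(E'_q)\ge\frac12e^{-2\lambda^2\eps R}\PP(E_q)$.

The modification enlarges $\Sigma$ and changes nothing beyond $q+2R$. So the largest start of a configuration in $E'_q$ lies in $[q,q+2R]$. Consequently no configuration belongs to more than $2R+1$ of the events $E'_q$.

Let $G_q$ be the intersection of $\{[q-d,q]\subset\Sigma\}$ with the event in $(H_\kappa)$, translated so that it controls $[q-\frac d2-w,q-\frac d2]$. It depends only on $\Sigma\cap(-\infty,q]$. By positive association and the Markov property at $q$,
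\begin{equation}\label{cost}
\PP\Big(\bigcup_q(E'_q\cap G_q)\Big)\ge\frac{c\,c_0\,e^{-\lambda d-\kappa w-2\lambda^2\eps R}}{2R+1}\ge L^{-C(\kappa+\eps)} .
\end{equation}

\emph{Comparison with the wall.}
Fix $\Sigma'\in E'_q\cap G_q$. Let $y'$ be the solution with datum $\Sigma'\cap I_3$. Let $\tilde y$ be the wall at $q$ of the unmodified configuration in $E_q$; its lag is at most $L^k$. The intervals and gaps of that configuration inside $[q,q+2R]$ have length at most $\rho$. Hence, at time $0$,
\begin{align}
y'&\le\tilde y&&\text{for }x\ge q+\rho,\label{far}\\
y'&\le\hat y:=\max\{e^{-2\eps}\tilde y,\,e^{-2(x-q+d)}\}&&\text{for }x\le q+R-2\rho .\label{near}
\end{align}
Let $y''$ be the solution with $y''(0)=\min\{y'(0),\hat y\}$.

First we apply Lemma \ref{sup} on $[0,T_0]$ to $2e^{-2(x-q+d)}$ and $\tilde y$, with $\alpha_0=e^{-2\eps}$, $\beta=2e^{-2d}$ and $\zeta(0)=0$. As $d$ is large, we get $y''(T_0)\le e^{-\eps}\tilde y+\zeta_0$ for $x\ge q-d/2$. Put $p=q-w$. On $[p,q-d/2]$ the event $G_q$ gives $y''(T_0)\le\zeta_0$. Together with the Lipschitz bound to the left of $p$, this yields
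$$y''(T_0)\le e^{-\eps}\big(e^{-2(x-p)}+\tilde y(T_0)\big)+\zeta_0\qquad\text{on }\mathbb R .$$
A second application of Lemma \ref{sup}, on $[T_0,T]$ with $\beta=e^{-2w}$, gives
$$y''(T)\le e^{-2(x-p)}+\tilde y(T)+\delta^2 .$$

We now use the locality estimate of Lemma \ref{loc}. By \eqref{near}, $y'(T)\le e^\delta y''(T)$ for $x\le q+R/2$. By \eqref{far}, $y'(T)\le e^\delta\tilde y(T)$ for $x\ge q+R/2$. In view of \eqref{spr}, the solution with datum $(\Sigma'\cap I_3)^\delta$ therefore satisfies the hypothesis of Lemma \ref{wall} at time $T$. It has a barrier at $p+1$ on $[T,t^*]$. We conclude by \eqref{cost} and \eqref{sprinkle}.
\end{proof}

\subsection{Formation of long domains}

\begin{proposition}\label{fill}
Let $\eps>0$. For large $L$, with probability at least $L^{-\eps}$, the solution with datum $\Sigma\cap I_9$ satisfies
\begin{equation}\label{long}
y(t^*,\cdot)\le L^{-1/3}\qquad\text{on }[L/4,3L/4].
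\end{equation}
On this event it takes positive values at all times up to $ce^L$.
\end{proposition}

\begin{proof}
We first assume $(H_\kappa)$, and prove \eqref{long} with probability at least $L^{-C(\kappa+\eps)}$ for $\eps<\frac14$. Let $u_b$ be the solution with datum $\Sigma\cap I_8$. Consider the three events:
\begin{itemize}
\item $u_b$ has a barrier on $[T,t^*]$ at some $p_1\in[L/10,L/5]$;
\item $u_b$ has a reflected barrier on $[T,t^*]$ at some $p_2\in[4L/5,9L/10]$, that is, $z_b(t,p_2-r_2(t))\ge r_2(t)$;
\item $T_-\le t_L$.
\end{itemize}
Divide $I_2$ into $40$ intervals of length $L/10$. By Proposition \ref{barrier} and invariance under translation and reflection, each of the first two events has probability at least $L^{-C(\kappa+\eps)}$. All three events are increasing. By \eqref{med}, their intersection has probability at least $L^{-C(\kappa+\eps)}$, with a larger $C$. At a negligible cost we also require $\partial\Sigma$ to meet $(0,L/20)$ and $(19L/20,L)$.

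On this event $\bar u>0$ after time $t_L$, and $\min\bar z$ is then nondecreasing. Lemma \ref{prof}(i) at the minimum point and \eqref{vir} give $\bar y(t^*)\le CL^{-1/2}$.

Let $y^+$ be the solution with $z^+(0)=z_b(0)+\delta$. The data of $u_b$ and $\bar u$ agree on $[L/20,19L/20]$. By Lemma \ref{loc} and \eqref{spr}, $y^+(T)\le e^{-\delta}\bar y(T)$ on $[p_1,p_2]$. Put $y_1=2e^{-2(x-p_1)}$ and $y_2=2e^{2(x-p_2)}$. The barriers give, for $T\le t\le t^*$,
$$y^+\le\tfrac12y_1\quad\text{for }x\le p_1+r_1,\qquad y^+\le\tfrac12y_2\quad\text{for }x\ge p_2-r_2 .$$
So in Lemma \ref{sup}, applied to $y_1,y_2,\bar y$ with $\alpha_0=e^{-\delta}$ and $\zeta_0=0$, only points with $p_1+r_1<x<p_2-r_2$ have to be checked. Since $\bar y\le y_b$, the Lipschitz bound gives at such points
$$y_1\bar y\le2e^{-4r_1},\qquad y_2\bar y\le2e^{-4r_2},\qquad y_1y_2\le4e^{-2(r_1+r_2)} .$$
We may thus take $\beta=4(e^{-4r_1}+e^{-4r_2})$, and we obtain
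$$y^+(t^*)\le y_1+y_2+\bar y(t^*)+C\delta^{3/2}\le L^{-1/3}\qquad\text{on }[L/4,3L/4].$$
Hence \eqref{long} holds for the datum $\Sigma^\delta\cap I_9$. The claimed probability follows from \eqref{sprinkle}.

We apply this first with $\kappa=\lambda$, and find that \eqref{long} has probability at least $L^{-C_1}$ for all large $L$. Given $\kappa,\zeta_0>0$, fix $L_0$ so large that $L_0^{-1/3}\le\zeta_0$ and $2C_1L_0^{-1}\log L_0\le\kappa$. Cover $[-w,0]$ by at most $2w/L_0+1$ translates of $[L_0/4,3L_0/4]$. By positive association the corresponding translates of \eqref{long} hold simultaneously with probability at least $L_0^{-C_1}e^{-\kappa w}$. This is $(H_\kappa)$, with $T_0$ the value of $t^*$ for $L_0$.

Since $\kappa$ and $\eps$ are now arbitrary, the first assertion follows. The second follows from Corollary \ref{slow} after time $t^*$. Before $t^*$ it holds because positive intervals are never created.
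\end{proof}

\subsection{The logarithmic law}
We can now prove the Main Theorem of the paper.

\begin{theorem}\label{main}
Let $\lambda>0$, and let $u$ solve \eqref{AC}, \eqref{data}. There is $C=C(\lambda)$ such that, for every $\eps>0$ and all sufficiently large $t$,
$$(\log t)^{-1-\eps}\le\cE(t)\le\frac C{\log t},$$
and
$$\PP\big(\ell(t)>(\log t)^{1+\eps}\big)\le e^{-(\log t)^{\eps/2}},\qquad\PP\big(\ell(t)\le r\big)\le\frac{Cr}{\log t}\quad(r\ge1).$$
\end{theorem}

\begin{proof}
\emph{Upper bound on the length.}
Let $L=\lceil2\log t\rceil$. Call a translate $I$ of $I_9$ \emph{good} if the solution with datum $\Sigma\cap I$ is still positive somewhere at time $t$. Its positive set lies in $I$, and $u$ lies above it. By Proposition \ref{fill}, $I$ is good with probability at least $L^{-\eps/4}$.

By positive association the same lower bound holds given that the left endpoint of $I$ is in $\Sigma$. Place boxes at mutual distance $L$. By the Markov property, each is good with conditional probability at least $\frac13L^{-\eps/4}$, given the preceding ones. Hence, for $D\ge40L$,
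\begin{equation}\label{good}
\PP\big([0,D]\text{ contains no good box}\big)\le\exp\big(-cDL^{-1-\eps/4}\big).
\end{equation}
The same holds for the negative phase, and for $[-D,0]$. Taking $D=\frac12(\log t)^{1+\eps}$ gives the upper bound on $\ell(t)$.

\emph{Lower bound on the energy.}
By \eqref{good} for both phases, $u(t)$ has a zero in $[0,(\log t)^{1+\eps/2}]$ with probability at least $\frac12$. Since $|z_x|\le1$, the energy within distance one of a zero is at least $c$. Stationarity gives $\cE(t)\ge c(\log t)^{-1-\eps/2}$.

\emph{Upper bound on the energy.}
By \eqref{en} and stationarity, $\cE$ is nonincreasing and $\int_0^\infty\EE u_t^2\le\cE(0)\le1$. By \eqref{good} with $\eps=1$, the interval $[0,L^3]$ contains a good box except with probability $1/t$.

Let $u_b$ be the solution belonging to that box. For $1\le s\le t$, at its maximum point we have $P\le W(u)\le W(u_b)\le C\Pi_b(s)$, by Lemma \ref{prof}(i). Integrating $P_x=-u_xu_t$, we get
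$$P(s,0)\le C\Pi_b(s)+\int_0^{L^3}|u_t(s,x)|\,dx .$$
With \eqref{vir} this yields $\int_{t/2}^t\EE P(s,0)\,ds\le CL^3\sqrt t$. So $\EE P(s,0)\le t^{-1/3}$ for some $s\in[t/2,t]$.

Put $Z=\frac1{32}\log t$. By Markov's inequality and Lemma \ref{prof}(i), with probability at least $1-t^{-1/6}$ we have $|z_x(s,x)|>\frac12$ at all $x\in[0,Z]$ with $|z(s,x)|\le Z$. Then $\{|z|<Z\}\cap[0,Z]$ has at most two components, and $z$ is monotone on each. Since $e\le\cosh^{-4}z$, the energy in $[0,Z]$ is at most $C$. Hence $\cE(t)\le\cE(s)\le C/Z+t^{-1/6}$.

\emph{Lower bound on the length.}
If $\ell(t)\le r$, there is a zero in $[-r,r]$, and the energy in $[-r-1,r+1]$ is at least $c$. Thus $\PP(\ell(t)\le r)\le Cr\,\cE(t)$.
\end{proof}

\section{Appendix}

\subsection{Estimates on the layered states}
\begin{proof}[Proof of Lemma \ref{prof}]
(i) Since $|z_{xx}|\le C$, we have $|z_x|\le\frac34$ on an interval of fixed length around $x$. There $P\ge ce^{-4|z(x)|}$. At the extremum of $z$ in $A$ we have $z_x=0$ and $|z|\le|A|/2$.

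(ii) Outside $(a,b)$ the first estimate follows from $|z_x|\le1$. Put $Z=\frac14\log(c_1/\Pi)$ with $c_1$ small. We may assume $Z\ge1$, since otherwise both estimates follow from $y\le1$ on $(a,b)$ and the Lipschitz bound.

By (i), $|z_x|>\frac12$ on $\{|z|\le Z\}$, and there $1-|z_x|\le2Pe^{4|z|}$. So $\{z\le Z\}\cap(a,b)$ consists of one monotone piece at each finite endpoint. For $0\le s\le Z$,
$$0\le s-z(a+s)\le2\Pi e^{4s}\le2c_1,$$
and hence $y(a+s)\le e^{-2s}+C\Pi e^{2s}$. In particular $y(a+Z)\le C\Pi^{1/2}$. The second estimate extends to $s>Z$ by the Lipschitz bound. The first follows from the same computation at $b$, the monotonicity of the two pieces, and the bound $y\le e^{-2Z}$ between them.
\end{proof}

\subsection{Locality}
\begin{lemma}\label{loc}
If $z(0)\ge z'(0)$ on $[x_0-r,x_0+r]$, then $z(t,x_0)\ge z'(t,x_0)-4e^{7t-r}$.
\end{lemma}

\begin{proof}
By \eqref{zy}, the difference $z'-z$ solves a linear parabolic equation with drift at most $4$ in modulus and zeroth order coefficient in $[0,2]$. Initially it is at most $2(|x-x_0|-r)_+\le4e^{-r}\cosh(x-x_0)$. The function $4e^{7t-r}\cosh(x-x_0)$ is a supersolution.
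\end{proof}

\subsection{Dilation of the random set}
\begin{lemma}\label{dil}
Inequality \eqref{dens} holds for every bounded interval $J$ and every $\theta>0$.
\end{lemma}

\begin{proof}
On a bounded interval of length $l$, a configuration with a given initial phase and $n$ ordered jumps has density $\frac12\lambda^ne^{-\lambda l}$. Translating jumps without changing their order therefore preserves the measure.

Given $D_{J,\theta}\Sigma$, we know which of its gaps have been shortened, except possibly for the first one that begins to the right of $J$. This leaves at most two choices. For each choice, the preimages are obtained by lengthening those gaps and inserting $j\ge0$ further gaps, each of length at most $2\theta$ and with left endpoint in $J$. The insertions have total weight at most $\sum_j(2\lambda^2\theta|J|)^j/j!$.
\end{proof}

\end{document}
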